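# Forcing a prescribed class of normal measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assume GCH. We show that any class of normal measures satisfying a necessary closure condition can be forced to generate exactly the normal measures of an extension, each measure extending uniquely. This removes the representability restriction from Carmody's theorem on lowering Mitchell rank. A variant of the forcing shows that linearity of the Mitchell order is consistent with supercompact, extendible and huge cardinals.

## 1. Introduction

For a normal measure $U$ on $\kappa$, let $j_U:V\to M_U$ be the ultrapower map and write $[f]_U=j_U(f\restriction\kappa)(\kappa)$. The Mitchell order is given by $U\lhd W$ iff $U\in M_W$. The rank of $U$ is $o(U)$, and $o(\kappa)$ is the set of these ranks. Recall that $o(U)=[o]_U$. Classes are definable with parameters.

### Previous results

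Carmody [C1, C2] proved under GCH that for every $F:\mathrm{Ord}\to\mathrm{Ord}$ there is an extension in which $o(\kappa)=\min\{o^V(\kappa),F(\kappa)\}$ whenever $F\restriction\kappa$ *represents* $F(\kappa)$. Here $f:\kappa\to V_\kappa$ represents $\alpha$ if $j(f)(\kappa)=\alpha$ for every $j:V\to M$ with critical point $\kappa$ and $M^\kappa\subseteq M$. Only $\kappa^+$ ordinals are representable, while $o(\kappa)$ can be $\kappa^{++}$.

Friedman and Magidor [FM] obtained any number of normal measures by forcing over $L[U]$. Over general ground models, Apter, Cummings and Hamkins [ACH] obtained $\kappa^+$ normal measures, and Kaplan [Kap] gave each normal measure a prescribed number of extensions. The exact counts of Apter, Kaplan and Poveda [AKP] at very large cardinals assume that the ground model already has a unique measure of rank 0.

Solovay, Reinhardt and Kanamori [SRK] asked whether a $2^\kappa$-supercompact $\kappa$ must have more than one normal measure of rank 0. Goldberg [G1] gave a conditional negative answer by proving that the Ultrapower Axiom makes $\lhd$ linear. In [G2, Chapter 2] he conjectures that linearity is consistent with an extendible cardinal. He also notes that even forcing the least measurable cardinal to have a unique normal measure is an open problem.

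### New results

Let $\mathcal X$ be a class of normal measures, and let $\mathcal X_\kappa$ consist of its measures on $\kappa$. For a normal measure $U$ on $\kappa$, put $\mathcal X^U=[\delta\mapsto\mathcal X_\delta]_U$. This is a set of normal measures $\lhd U$. Call $\mathcal X$ **closed** if $\mathcal X^U\subseteq\mathcal X$ for all $U\in\mathcal X$.

**Theorem A.** Assume GCH and let $\mathcal X$ be closed. There is a class forcing extension, preserving cofinalities and GCH, in which:

1. each $U\in\mathcal X$ extends to exactly one normal measure $U^*$, and there are no other normal measures;
2. $j_{U^*}\restriction V=j_U$;
3. $U^*\lhd W^*$ iff $U\in\mathcal X^W$.

Closedness is necessary for (1) and (2). Every singleton is closed, so over any model of GCH, any measurable cardinal can be forced to have a unique normal measure.

Call $F:\mathrm{Ord}\to\mathrm{Ord}$ **admissible** if for all $\kappa$ and all $\beta<F(\kappa)$, some normal measure $U$ on $\kappa$ has $[F]_U=\beta$.

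**Theorem B.** Assume GCH. Each of the following can be forced while preserving cofinalities and GCH.

1. $o=F$, for any given admissible $F$.
2. For any given $F$: $o\le\min\{o^V,F\}$ everywhere, with equality at every $\kappa$ such that, in $V$,
$$[F]_U\ge o(U)\quad\text{for all normal measures $U$ on $\kappa$ with } o(U)<F(\kappa).\tag{$*$}$$
3. For any given $\kappa$ and **any** $\alpha\le o^V(\kappa)$: $o(\kappa)=\alpha$, and every other cardinal keeps its rank.

Representability implies $(*)$, so (2) contains Carmody's theorem. Part (1) is optimal among extensions whose normal ultrapower maps restrict to normal ultrapower maps of $V$.

Let LM be the statement: GCH holds, and for every $\kappa$ the normal measures on $\kappa$ are linearly ordered by $\lhd$.

**Theorem C.**

1. If ZFC with a supercompact cardinal is consistent, so is ZFC + LM with a supercompact cardinal.
2. If ZFC + GCH with a 2-huge cardinal is consistent, so is ZFC + LM with a huge cardinal, and hence also ZFC + LM with a proper class of extendible cardinals.

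This answers the question of [SRK] negatively and proves Goldberg's conjecture relative to large cardinals alone. We make no claim about the Ultrapower Axiom itself, or about the Mitchell order on supercompactness measures.

**Method and credit.** A tree forcing kills every normal measure that passes none of a list of tests. The tests come from a generic sequence of guesses that treats the measures in $\mathcal X$ specially. A diagonal lemma shows that $M_U$ cannot detect the special treatment of $U$, and this allows $j_U$ to lift.

Nonstationary support and its fusion argument come from [FM]; see also [AKP]. Fusion of trees and its use in lifting come from [Kan1, FT]. Generic ordinals below $\delta^+$, analysed by canonical functions, appear in [Kap]. We use gap forcing as in [ACH, Kap]. Section 8 uses a form of almost disjoint coding [JS].

## 2. Iterations

Assume GCH throughout. Let $I$ be the class of inaccessible cardinals, and let $\alpha^+$ be the least infinite cardinal above $\alpha$. Stronger conditions are smaller. We use the standard facts on lifting embeddings from [Cu], and the following case of Hamkins' theorem.

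**Gap forcing theorem [H].** Let $V[G]$ be a set forcing extension by $\mathrm{Add}(\omega,1)*\dot{\mathbb R}$, where $\dot{\mathbb R}$ is forced to be ${\le}\omega_1$-strategically closed. If $W$ is a normal measure in $V[G]$, then $W\cap V\in V$.

Fix the usual coding of sets by sets of ordinals, using Gödel pairing and the Mostowski collapse. If $c\subseteq\kappa$ codes $z\in H(\kappa^+)$, let $z[\delta]$ be the set coded by $c\cap\delta$, or $\emptyset$ if there is none. We call $\delta\mapsto z[\delta]$ a *canonical function* for $z$. Any embedding with critical point $\kappa$ maps it to a function whose value at $\kappa$ is $z$.

For $\delta\in I$, a **$\delta$-iterand** is a poset $\mathbb Q\subseteq H(\delta^{++})$ with a weakest element, preserving cofinalities and GCH, together with a map $\ell:\mathbb Q\to\delta+1$ such that:

- $q'\le q$ implies $\ell(q')\ge\ell(q)$;
- $\{q:\ell(q)\ge\mu\}$ is dense for every $\mu<\delta$;
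- every directed $D$ with $|D|<\delta$ and $|D|\le\sup\ell''D$ has a lower bound.

All our iterations add a Cohen real at stage $\omega$ and force with a $\delta$-iterand at each $\delta\in I$. A condition is a function $p$ on a set of stages such that $\operatorname{dom}p\cap\lambda$ is nonstationary in every $\lambda\in I$. Each $p(\delta)$ is a name for an element of $\dot{\mathbb Q}_\delta$. With the usual choice of names, $|\mathbb P_\delta|\le\delta^+$ and $|\mathbb P_{\delta+1}|\le\delta^{++}$.

Write $G_\alpha$ for the $\mathbb P_\alpha$-generic, $H_\delta$ for the generic at stage $\delta$, and $p^{>\nu}$ for the tail of $p$ above $\nu$. A tail $q$ is *$\mu$-long* if $\ell(q(\delta))\ge\mu$ is forced for every $\delta\in\operatorname{dom}q$.

**Lemma 2.1.** Let $\nu\ge\omega$, and let $\mu$ be an infinite cardinal below every inaccessible greater than $\nu$. In $V[G_{\nu+1}]$, the $\mu$-long tails form a dense, ${\le}\mu$-directed closed subset of the remaining forcing.

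*Proof.* For density, extend each coordinate. A directed set $D$ of size at most $\mu$ is covered by a set of tails in $V$ of size at most $\mu\cdot|\mathbb P_{\nu+1}|$. The union of their domains is a permitted domain. Define a lower bound on it recursively. The part below $\delta$ forces that the $\delta$-th coordinates of members of $D$ are directed, so we can name a lower bound for them with $\ell\ge\mu$. ∎

In particular the class iteration is progressively closed, so it preserves ZFC.

**Lemma 2.2.** Let $\kappa\in I$ and let $D_\alpha\subseteq\mathbb P_\kappa$ be dense open for $\alpha<\kappa$. For densely many $p$ there is a club of $\alpha$ for which
$$\{r\in\mathbb P_{\alpha+1}:r\cup p^{>\alpha}\in D_\alpha\}$$
is dense below $p\restriction(\alpha+1)$.

*Proof.* Starting from any $p_0$, we build descending $p_i$, clubs $C_i$ disjoint from $\operatorname{dom}p_i$, and a continuous increasing sequence of ordinals $\nu_i>\omega$, for $i<\kappa$. At nonlimit $i$ choose $\nu_i\in\bigcap_{k\le i}C_k$. All later conditions will agree with $p_i$ on $\nu_i+1$.

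Given $p_i$, take a maximal antichain below $p_i\restriction(\nu_i+1)$ consisting of restrictions of conditions $q\le p_i$ in $D_{\nu_i}$. Mix the tails of these $q$ along the antichain. The union of their domains is permitted, since $|\mathbb P_{\nu_i+1}|$ is below the next inaccessible. Extend the mixed tail to be $\nu_i$-long. This gives $p_{i+1}$.

At a limit $i$, the ordinal $\nu_i$ lies in no earlier domain. Below $\nu_i$ the conditions have stabilized, and their union has domain disjoint from the club $\{\nu_k:k<i\}$. Above $\nu_i$ we take coordinatewise lower bounds. These exist because the values of $\ell$ have supremum at least $\nu_i\ge i$.

Finally take $p=\bigcup_i p_i\restriction(\nu_i+1)$ and the club $\{\nu_i:i<\kappa\}$. ∎

**Lemma 2.3.** Let $\kappa\in I$.

(a) Suppose $f\in V[G_\kappa]$ and $f(\alpha)\in V[G_{\alpha+1}]$ for all $\alpha<\kappa$. Then $V$ contains a club $C$ and a sequence $\langle\tau_\alpha:\alpha\in C\rangle$, with $\tau_\alpha$ a $\mathbb P_{\alpha+1}$-name for $f(\alpha)$.

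(b) Every subset of $V$ of size at most $\kappa$ in $V[G_\kappa]$ is covered by a set of size at most $\kappa$ in $V$.

(c) If $U\in V$ is a normal measure on $\kappa$, then $M_U[G_\kappa]$ is closed under $\kappa$-sequences in $V[G_\kappa]$.

(d) The iteration and its initial segments preserve cofinalities and GCH.

*Proof.* For (a), apply Lemma 2.2 to the sets of conditions forcing $\dot f(\alpha)$ to equal some $\mathbb P_{\alpha+1}$-name, and mix names.

Given $e:\kappa\to\mathrm{Ord}$, Lemma 2.1 lets us apply (a) to $\alpha\mapsto e\restriction\alpha$. Each name allows fewer than $\kappa$ possible ordinal values, which gives (b). With nice names, the sequence of names belongs to $M_U$, which gives (c). For $e:\kappa\to2$ it belongs to $H(\kappa^+)^V$, so $2^\kappa=\kappa^+$ in $V[G_\kappa]$.

Prove (d) by induction on the length $\theta$. Only limit points $\theta$ of $I$ need attention. Sequences of ordinals of length less than $\theta$ appear at earlier stages. So GCH holds below $\theta$, and no cofinality is changed to a value below $\theta$. If $\theta$ is singular, it follows that $2^\theta=\theta^{\operatorname{cf}\theta}=\theta^+$. If $\theta\in I$, we have just shown that $2^\theta=\theta^+$ and that no cofinality is changed to $\theta$. The bound $|\mathbb P_\theta|\le\theta^+$ handles the rest. ∎

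**Lemma 2.4.** Let $U\in V$ be a normal measure on $\kappa$, and let $H'$ be $M_U[G_\kappa]$-generic for stage $\kappa$ of $j_U(\mathbb P_\kappa)$. Exactly one $M_U$-generic $G'\subseteq j_U(\mathbb P_\kappa)$ contains $G_\kappa*H'$ and $j_U''G_\kappa$. It is generated by the conditions
$$r\cup j_U(p)^{>\kappa}\qquad(r\in G_\kappa*H',\ p\in G_\kappa).$$

*Proof.* We have $j_U(\mathbb P_\kappa)\restriction\kappa=\mathbb P_\kappa$. Since $\operatorname{dom}p$ is nonstationary, $j_U(p)\restriction(\kappa+1)=p$. Thus the displayed conditions are directed, include $j_U''G_\kappa$, and belong to any suitable $G'$.

Write a dense open set in $M_U$ as $D=[\alpha\mapsto D_\alpha]_U$, and take $p\in G_\kappa$ as in Lemma 2.2. The $r$ with $r\cup j_U(p)^{>\kappa}\in D$ are dense below $p$, so one lies in $G_\kappa*H'$. ∎

## 3. A tree forcing that imposes tests

Fix $\kappa\in I$. Let $\Omega$ be the tree of sequences $t$ of length less than $\kappa$ with $t(\alpha)<\alpha^+$ for all $\alpha$. It has at most $\delta^+$ nodes of length $\delta+1$. Suppose we are given:

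- nodes $g_\delta$ of length $\delta$, for $\delta\in I\cap\kappa$;
- nonempty families $\mathcal F_\eta\subseteq P(\kappa)$ for $\eta<\kappa^+$, called **tests**.

A canonical function $h$ for some $\eta<\kappa^+$ and a set $X\in\mathcal F_\eta$ determine a **ban** $b_{h,X}$. For $t$ of length $\delta$, put
$$b_{h,X}(t)=\begin{cases}\emptyset&\text{if }\delta\in X\cap I\text{ and }t=g_\delta,\\ \{h(\delta)\}&\text{otherwise.}\end{cases}$$

A condition in $\mathbb T$ is a nonempty subtree $T\subseteq\Omega$, closed under unions of chains of length less than $\kappa$, with the following properties. Write $\mathrm{Suc}_T(t)=\{\beta:t^\frown\beta\in T\}$.

**(T1)** For $t\in T$ of length $\delta$, the set $\mathrm{Suc}_T(t)$ is a singleton or is cobounded in $\delta^+$.

**(T2)** There are bans $\langle b_i:i<\kappa\rangle$ and a club $C\subseteq\kappa$ such that, for every $t\in T$ of length $\delta\in C$,
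$$\delta^+\setminus\mathrm{Suc}_T(t)\subseteq\bigcup_{i<\delta}b_i(t).$$

The order is inclusion, and $|\mathbb T|\le\kappa^+$. Let $\ell(T)$ be the length of the stem of $T$. For $t\in T$, let $T_t$ be the condition consisting of the nodes of $T$ comparable with $t$.

Up to $\kappa$ witnesses $(\vec b^{\,k},C^k)$ to (T2) can be *merged*. List all the $b^k_i$ in one sequence $\vec b$ by Gödel pairing. For club many $\delta$, we have $\delta\in\bigcap_{k<\delta}C^k$, and every $b^k_i$ with $k,i<\delta$ occurs in $\vec b\restriction\delta$.

**Lemma 3.1.**

(a) If $D\subseteq\mathbb T$ is nonempty and directed, $|D|<\kappa$ and $|D|\le\sup\ell''D$, then $\bigcap D\in\mathbb T$.

(b) Let $D_\delta$ be dense open for $\delta<\kappa$. Densely many $T$ satisfy $T_t\in D_\delta$ for all $\delta$ and all $t\in T$ of length $\delta+1$.

(c) The generic filter consists of the conditions having a certain $g:\kappa\to\kappa$ as a branch. For each ban $b$, we have $g(\delta)\notin b(g\restriction\delta)$ on a club.

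(d) Each $f:\kappa\to\mathrm{Ord}$ in the extension has the form $f(\delta)=\Phi(g\restriction(\delta+1))$, with $\Phi:\Omega\to\mathrm{Ord}$ in the ground model.

*Proof.* (a) The union of the stems belongs to every member of $D$. At a node of length $\delta$ extending it, we intersect a directed family of at most $|\delta|$ successor sets. If one is a singleton, it is contained in all the others. Otherwise the intersection is cobounded. This gives (T1), and merging gives (T2).

(b) Build a descending sequence $\langle T^\delta:\delta\le\kappa\rangle$, taking intersections at limits. To obtain $T^{\delta+1}$, choose an extension of $(T^\delta)_t$ in $D_\delta$ for each $t\in T^\delta$ of length $\delta+1$, and take the union. This is a condition by merging, and it retains all nodes of length at most $\delta+1$.

At a limit $\lambda<\kappa$, the successor sets at levels below $\lambda$ have stabilized. The argument for (a) applies at the other levels. At $\kappa$, all successor sets have stabilized, so (T1) holds. For $t\in T^\kappa$ of limit length $\delta$,
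$$\mathrm{Suc}_{T^\kappa}(t)=\bigcap_{i<\delta}\mathrm{Suc}_{T^i}(t).$$
Hence merging the witnesses for all the $T^i$ gives (T2).

(c) Let $g$ be the union of the stems in the filter. Given $T$, densely many conditions are contained in $T$ or have stem outside $T$. This proves the first assertion. Given a ban $b$ and a witness $C$ for $T$, remove the successors in $b(t)$ at every node $t$ whose length is in $C$. The successor sets at these levels remain cobounded, so the result is a condition. It forces the second assertion.

(d) Apply (b) to the conditions deciding $\dot f(\delta)$. ∎

## 4. Normal measures after iterating the tree forcing

Suppose that for each $\kappa\in I$ we define, uniformly in $V[G_\kappa]$, a ${\le}\kappa$-directed closed, $\kappa^{++}$-c.c. poset $\mathbb A_\kappa\subseteq H(\kappa^{++})$ with a weakest element. Suppose its generic $A_\kappa$ yields a sequence $s_\kappa:\kappa^+\to H(\kappa^+)$. Suppose also that tests are defined absolutely from $s_\kappa$, $\langle A_\delta:\delta<\kappa\rangle$ and $H(\kappa^+)^{V[G_\kappa]}$.

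At stage $\kappa$ we force with $\mathbb A_\kappa*\dot{\mathbb T}_\kappa$. Here $\mathbb T_\kappa$ uses these tests and the branches $g_\delta$ added at earlier stages, and it adds the branch $g_\kappa$. More exactly, $\mathbb Q_\kappa$ is the dense set of pairs $(a,T)$ with $a\Vdash\check T\in\dot{\mathbb T}_\kappa$, and $\ell(a,T)=\ell(T)$.

This poset is $\kappa^{++}$-c.c. and has size at most $\kappa^{++}$. By Lemma 3.1 it adds no sequences of ordinals of length less than $\kappa$, and it preserves $\kappa^+$ and $2^\kappa=\kappa^+$. So it is a $\kappa$-iterand. Since $|\mathbb P_\kappa|\le\kappa^+$, the poset $\mathbb P_{\kappa+1}$ is also $\kappa^{++}$-c.c.

A **lift** is an elementary map $j:V[G_\kappa]\to M[G']$ extending an embedding $V\to M$ that is definable in $V$, has critical point $\kappa$, and satisfies $M^\kappa\subseteq M$. Let $A^j,s^j,g^j$ be the objects added by $G'=j(G_\kappa)$ at stage $\kappa$. Say that $j$ **passes test $\eta$** if $\kappa\in j(X)$ for all $X\in\mathcal F_\eta$. Write $\mathbb A^U$ for the version of $\mathbb A_\kappa$ used at stage $\kappa$ of $j_U(\mathbb P_\kappa)$.

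**Lemma 4.1.** If $g^j=g_\kappa$ and $j$ passes test $\eta$, then $g_\kappa{}^\frown\eta\in j(T)$ for every $T$ in the $\mathbb T_\kappa$-generic.

*Proof.* The tree $T$ and its witnesses $\vec b,C$ belong to $V[G_\kappa]$. Since $j(T)$ is closed, $g_\kappa\in j(T)$. Also $\kappa\in j(C)$. So it suffices to show that $\eta\notin j(b_i)(g_\kappa)$ for $i<\kappa$.

If $b_i$ comes from a test $\eta'\ne\eta$, this set is contained in $\{\eta'\}$. If $b_i$ comes from test $\eta$, the hypotheses make it empty. ∎

**Lemma 4.2.** Let $U\in V$ be a normal measure on $\kappa$. Suppose $A'\in V[G_\kappa][A_\kappa]$ is $M_U[G_\kappa]$-generic for $\mathbb A^U$ and yields the sequence $s_\kappa$. Then in $V[G_{\kappa+1}]$ there is a lift $j$ of $j_U$ with $A^j=A'$ and $g^j=g_\kappa$. If $j$ passes a test, then $U$ extends to a normal measure in $V[G_{\kappa+1}]$.

*Proof.* By Lemma 2.3(c), the models $M_U[G_\kappa][A']\subseteq V[G_\kappa][A_\kappa]$ have the same $H(\kappa^+)$. Hence they have the same tests and the same tree forcing. So $g_\kappa$ is generic over the smaller model, and Lemma 2.4 gives $j$.

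Every element of the target of $j$ has the form $j(f)(\kappa)$. The filter $A_\kappa$ meets the intersection of any $\kappa$ dense open sets, so $j''A_\kappa$ generates a generic filter. Extend $j$ to $V[G_\kappa][A_\kappa]$ using it.

Suppose $j$ passes test $\eta$, and put $t=g_\kappa{}^\frown\eta$. By Lemma 4.1, the trees $j(T)_t$, for $T$ in the generic, form a directed set of conditions. By Lemma 3.1(b) this set meets every dense open set $j(\vec D)(\kappa)$. So $j$ extends to $V[G_{\kappa+1}]$, definably in that model. Its derived normal measure extends $U$. ∎

**Lemma 4.3.** Let $W$ be a normal measure on $\kappa$ in $V[G_{\kappa+1}]$. Put $U=W\cap V$, $j=j_W\restriction V[G_\kappa]$ and $\eta=[g_\kappa]_W$. Then $U\in V$, $j_W\restriction V=j_U$, and $j$ passes test $\eta$. Moreover, $W$ is determined by $U$, $A^j$ and $\eta$.

*Proof.* The gap forcing theorem and Lemma 2.1 give $U\in V$.

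Let $f:\kappa\to\mathrm{Ord}$ be in $V[G_{\kappa+1}]$, and take $\Phi$ from Lemma 3.1(d). By closure, $\Phi\in V[G_\kappa]$. Its restriction to the nodes of length $\delta+1$ lies in $V[G_{\delta+1}]$ and takes at most $\delta^+$ values. By Lemma 2.3(a) and the $\delta^{++}$-c.c., there is $e\in V$ such that
$$f(\delta)\in\{e(\delta,\beta):\beta<\delta^+\}$$
for all inaccessible $\delta$ in a club. Write $f(\delta)=e(\delta,\beta(\delta))$. Then $[\beta]_W<\kappa^+$, so $\beta$ agrees modulo $W$ with a canonical function from $V$. Hence $f$ agrees modulo $W$ with a function from $V$. It follows that $j_W\restriction V=j_U$.

We have $\eta<\kappa^+$. Let $h$ be canonical for $\eta$, and let $X\in\mathcal F_\eta$. For $W$-almost all $\delta$, Lemma 3.1(c) gives
$$h(\delta)=g_\kappa(\delta)\notin b_{h,X}(g_\kappa\restriction\delta).$$
For these $\delta$ we have $\delta\in X$ and $g_\kappa\restriction\delta=g_\delta$. So $j$ passes test $\eta$, and $g^j=g_\kappa$.

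Now $A^j$ and $g_\kappa$ determine the stage $\kappa$ generic of $j(G_\kappa)$. By Lemma 2.4, $U$ and $A^j$ therefore determine $j$. Finally, let $Y\subseteq\kappa$ have characteristic function given by $\Phi$ as in Lemma 3.1(d). Then $Y\in W$ iff $j(\Phi)(g_\kappa{}^\frown\eta)=1$. ∎

**Proposition 4.4.** The conclusions of Theorem A hold if the following are true for every normal measure $U\in V$, on any $\kappa$.

**(E)** If $U\in\mathcal X$, there is $A'$ as in Lemma 4.2 whose lift passes a test.

**(U)** If a lift $j$ of $j_U$ in $V[G_{\kappa+1}]$ passes test $\eta$, then $U\in\mathcal X$, and $A^j$ and $\eta$ depend only on $U$.

*Proof.* The forcing after stage $\kappa$ adds no $\kappa^+$-sequences of ordinals. So Lemmas 4.2 and 4.3 give (1) and (2).

For (3), let $W\in\mathcal X_\kappa$ and apply $j_{W^*}$ to the statement that (1) holds below $\kappa$. By (2), the normal measures on $\kappa$ in $M_{W^*}$ are exactly the extensions of members of $\mathcal X^W$, one for each member. They are normal measures of $V[G]$, so (1) identifies them. ∎

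The last paragraph also shows that (1) and (2) imply $\mathcal X^W\subseteq\mathcal X$. This is the necessity of closedness.

## 5. Guesses

Fix $\kappa\in I$, and let $\Sigma=([P(\kappa)]^{\le\kappa})^V$. The next argument is modelled on the usual proof of $\diamondsuit$ at a measurable cardinal.

**Lemma 5.1.** In $V$, let $U_i$ for $i<\kappa$ be normal measures on $\kappa$. Let $K\in\bigcap_iM_{U_i}$ be a function on $\Sigma$ with $K(x)\in[P(x)]^{\le\kappa}$. Then some $x\in\Sigma$ satisfies $U_i\cap x\notin K(x)$ for all $i$.

*Proof.* Write $K=[f_i]_{U_i}$. We may assume that for $\delta\in I\cap\kappa$, $f_i(\delta)$ is a function on $[P(\delta)]^{\le\delta}$ whose values have size at most $\delta$.

Define $a(\delta)\subseteq\delta$ by recursion on $\delta<\kappa$, with $a(\delta)=\emptyset$ for $\delta\notin I$. For inaccessible $\delta\le\kappa$ put
$$X^\delta_\alpha=\{\epsilon<\delta:\alpha\in a(\epsilon)\},\qquad x_\delta=\{X^\delta_\alpha:\alpha<\delta\}.$$
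For $\delta\in I\cap\kappa$, choose $a(\delta)$ different from each of the at most $\delta$ sets
$$\{\alpha<\delta:X^\delta_\alpha\in y\}\qquad(i<\delta,\ y\in f_i(\delta)(x_\delta)).$$

Fix $i$. By Łoś's theorem, $[a]_{U_i}\ne\{\alpha<\kappa:X^\kappa_\alpha\in y\}$ for every $y\in K(x_\kappa)$. But $[a]_{U_i}=\{\alpha<\kappa:X^\kappa_\alpha\in U_i\}$. Hence $U_i\cap x_\kappa\notin K(x_\kappa)$. ∎

A **guess** is a function $d:x\to2$ in $V$ with $x\in\Sigma$. It is **correct** for a normal measure $U\in V$ if $d^{-1}(1)=U\cap x$. A **blank** is a guess with $d(\emptyset)=1$, so it is correct for no measure. A **guess sequence** is a sequence of guesses whose domains are weakly increasing under inclusion.

By Lemma 2.3(b), a guess sequence of length less than $\kappa^+$ in $V[G_\kappa]$ can be continued in either of two ways:

- by a blank whose domain contains a given $x\in\Sigma$;
- by a guess that is correct for a given $U$ and for none of $\kappa$ given other measures.

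**Lemma 5.2.** Let $U\in V$ be a normal measure on $\kappa$. Let $u\in V[G_\kappa]$ be a set of at most $\kappa$ normal measures $W$ of $V$, each satisfying $U=W$ or $U\lhd W$. Let $\langle R_x:x\in\Sigma\rangle\in M_U[G_\kappa]$, where $R_x$ is a set of at most $\kappa$ guesses whose domains contain $x$. Then for some $x$, no guess in $R_x$ is correct for any member of $u$.

*Proof.* By covering, assume $U\in u\in V$. Take a name $\dot R\in M_U$, and let $p$ be any condition forcing the hypothesis on $\dot R$ over $M_U$.

Work in $M_U$ and use Lemma 2.3(b) there. For each $x$ choose $p_x\le p$ and $K(x)\in[P(x)]^{\le\kappa}$ such that
$$p_x\Vdash\forall d\in\dot R_x\ \ d^{-1}(1)\cap x\in K(x).$$
If $U\lhd W$, then $M_W$ computes the ultrapower of $V_\kappa$ by $U$, which contains $K$. Thus $K\in M_W$ for every $W\in u$.

For the $x$ given by Lemma 5.1, the condition $p_x$ forces the conclusion. Since $p$ was arbitrary, genericity over $V$ finishes the proof. ∎

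In both constructions below, $s_\kappa$ includes a guess sequence $\langle d_\xi:\xi<\kappa^+\rangle$. Put
$$S_U=\{\xi:d_\xi\text{ is correct for }U\}.$$
Let $B_\xi$ be a diagonal intersection of the sets to which $d_\xi$ assigns 1 and the complements of the sets to which it assigns 0. Let
$$Y_\xi=\{\delta\in I\cap\kappa:(s_\kappa\restriction\xi)[\delta]\subseteq s_\delta\}.$$
If $j$ is a lift and $U$ is the normal measure derived from $j\restriction V$, then
$$\kappa\in j(B_\xi)\iff\xi\in S_U,\qquad\quad \forall\xi\ \big(\kappa\in j(Y_\xi)\big)\iff s^j=s_\kappa.\tag{5.1}$$
When we put such sets in a test, we include them for *all* choices of enumerations and canonical functions. This makes the tests absolute, as Section 4 requires.

## 6. Proof of Theorem A

Work in $V[G_\kappa]$. A condition $a\in\mathbb A_\kappa$ consists of:

- a sequence $s^a=\langle(d_\xi,e_\xi):\xi<\gamma^a\rangle$ with $\gamma^a<\kappa^+$, where the $d_\xi$ form a guess sequence and $e_\xi\subseteq\xi$;
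- a set $u^a\subseteq\mathcal X_\kappa$ of size at most $\kappa$;
- sets $c_i^a\subseteq\gamma^a$, closed in $\gamma^a$, for $i\in u^a\cup\{*\}$.

We require that whenever $W\in u^a$, $\xi\in c_W^a$ and $d_\xi$ is correct for $W$, we have $e_\xi=c^a_W\cap\xi$. There is no such requirement on $c_*^a$. A stronger condition enlarges $u^a$ and end-extends $s^a$ and each $c^a_i$, adding no points below $\gamma^a$.

The union of a directed set of at most $\kappa$ conditions is a condition. Conditions with the same $s^a$ that agree on their common indices are compatible, so the $\Delta$-system lemma gives the $\kappa^{++}$-c.c.

We can always add a new index $W$ with $c_W=\emptyset$. We can also append a blank at $\gamma^a$ and put $\gamma^a$ into every $c_i$. So the generic yields a sequence $s_\kappa$ of length $\kappa^+$, clubs $C_W\subseteq\kappa^+$ for $W\in\mathcal X_\kappa$, and a club $E_\kappa$ from the index $*$. These objects determine the generic, since any two conditions agreeing with them are compatible.

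Call a club $C\subseteq\kappa^+$ a **key for $U$** if $C\cap\xi=e_\xi$ for all $\xi\in C\cap S_U$.

**Lemma 6.1.** Let $U\in V$ be a normal measure on $\kappa$. In $V[G_{\kappa+1}]$, if $U\in\mathcal X$ then $C_U$ is the only key for $U$. If $U\notin\mathcal X$, there is no key for $U$.

*Proof.* Clearly $C_U$ is a key when $U\in\mathcal X$. When $U\notin\mathcal X$, read $c^a_U$ as $\emptyset$ below.

If the lemma fails, some $(a_0,T_0)\in\mathbb Q_\kappa$ forces that $\dot C$ is a key for $U$ and that $\dot C\cap\gamma^{a_0}\ne c_U^{a_0}$. We may assume that $T_0$ has infinite stem, and that $U\in u^{a_0}$ if $U\in\mathcal X$.

Choose a descending sequence $(a_n,T_n)$ such that $(a_{n+1},T_{n+1})$ forces $\dot C$ to meet $[\gamma^{a_n},\gamma^{a_{n+1}})$. Let $a$ be the union of the $a_n$, and put $\gamma=\gamma^a$ and $T=\bigcap_nT_n$. Then $(a,T)$ is a condition forcing $\gamma\in\dot C$.

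Append a guess $d_\gamma$ that is correct for $U$ and for no other member of $u^a$. Set $e_\gamma=c_U^a$, and put $\gamma$ into each $c_i$ with $i\in u^a\cup\{*\}$. The result is a condition. Together with $T$, it forces $\gamma\in\dot C\cap S_U$ and $\dot C\cap\gamma\ne e_\gamma$. This is a contradiction. ∎

Let $\mathcal F_\eta=\{\emptyset\}$ for $\eta>0$. Let $\mathcal F_0$ consist of the sets $Y_\xi$ and the sets
$$\{\delta\in I\cap\kappa:\ (\delta\in B_\xi\ \wedge\ \xi[\delta]\in E_\delta)\ \to\ E_\delta\cap\xi[\delta]=e_\xi[\delta]\}\qquad(\xi<\kappa^+).$$
By (5.1), a lift $j$ of $j_U$ passes test $\eta$ exactly when $\eta=0$, $s^j=s_\kappa$, and the club added by $A^j$ at index $*$ is a key for $U$.

**Verification of (U).** Suppose $j$ passes a test. By Lemma 6.1, $U\in\mathcal X$ and the club of $A^j$ at index $*$ is $C_U$. For $W\in\mathcal X^U$, the club of $A^j$ at index $W$ is a key for $W$, because $s^j=s_\kappa$. So it equals $C_W$. Thus $A^j$ is determined by $U$, and $\eta=0$.

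**Verification of (E).** Let $U\in\mathcal X_\kappa$. By closedness and Lemma 2.3(c), $\mathbb A^U$ consists of the $a\in\mathbb A_\kappa$ with $u^a\subseteq\mathcal X^U$. Note that $U\notin\mathcal X^U$.

For $a$ with $U\in u^a$, define $\pi(a)\in\mathbb A^U$ as follows. Keep $s^a$ and the sets $c^a_W$ for $W\in u^a\cap\mathcal X^U$, and place $c_U^a$ at index $*$. The map $\pi$ preserves order. We claim that $\pi''A_\kappa$ generates an $M_U[G_\kappa]$-generic filter $A'$.

Let $D\in M_U[G_\kappa]$ be dense in $\mathbb A^U$. Take $a$ with $U\in u^a$, and put $\gamma=\gamma^a$. Working in $M_U[G_\kappa]$, do the following for each $x\in\Sigma$. Append to $\pi(a)$ a blank whose domain contains $x$, put $\gamma$ into each closed set, and extend the result to some $b_x\in D$.

By Lemma 5.2, there is $x$ such that no guess of $b_x$ at a position $\ge\gamma$ is correct for $U$. Define $a'$ by $s^{a'}=s^{b_x}$, $u^{a'}=u^a\cup u^{b_x}$, and
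$$c_U^{a'}=c_*^{b_x},\qquad c_W^{a'}=c_W^{b_x}\ \ (W\in u^{b_x}),\qquad c_i^{a'}=c_i^a\cup\{\gamma\}\ \text{ for all other indices }i.$$
The requirement at $U$ holds because no new guess is correct for $U$. At members of $u^{b_x}$ it is inherited from $b_x$. At the other indices it holds because $d_\gamma$ is a blank. So $a'\le a$ and $\pi(a')=b_x\in D$. This proves the claim.

The filter $A'$ yields $s_\kappa$, and its club at index $*$ is the key $C_U$. So its lift passes test 0. Proposition 4.4 now gives Theorem A. ∎

## 7. Proof of Theorem B

(1) Let $\mathcal X_\kappa=\{U:[F]_U<F(\kappa)\}$. If $U\in\mathcal X_\kappa$ and $W\in\mathcal X^U$, then
$$[F]_W<[F]_U<F(\kappa),$$
because $M_U$ computes $[F]_W$ correctly. So $\mathcal X$ is closed. Apply Theorem A.

Suppose inductively that $o^{V[G]}$ and $F$ agree below $\kappa$. Then $o(U^*)=[F]_{U^*}=[F]_U$ for $U\in\mathcal X_\kappa$. By admissibility, these ranks are exactly the ordinals below $F(\kappa)$.

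The same computation proves the optimality claim. Suppose $o^{V[G]}=F$ is a class of $V$, and every normal ultrapower map $j_W$ restricts to some $j_U$. Then each $\beta<F(\kappa)$ has the form $o(W)=[F]_W=[F]_U$, so $F$ is admissible.

(2) Define $F'$ recursively. Let $F'(\kappa)$ be the least $\beta$ such that either $\beta=F(\kappa)$ or no normal measure $U$ on $\kappa$ has $[F']_U=\beta$. Then $F'$ is admissible and $F'\le F$. Also $F'\le o$, since inductively $[F']_U\le o(U)<o(\kappa)$.

We show by induction that $(*)$ at $\kappa$ implies $F'(\kappa)=\min\{o(\kappa),F(\kappa)\}$. Let $\beta$ be below this minimum, and take $U$ with $o(U)=\beta$. Every $W\lhd U$ has $o(W)<F(\kappa)$, so $(*)$ holds at $\kappa$ in $M_U$ for $j_U(F)$. Applying $j_U$ to the induction hypothesis gives
$$[F']_U=\min\{o(U),[F]_U\}=\beta.$$
This proves the claim. Now apply (1) to $F'$.

(3) Let $F(\kappa)=\alpha$, and let $F=o$ elsewhere. Then $[F]_U=o(U)$ for every normal measure $U$, so $(*)$ holds everywhere. Apply (2). ∎

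## 8. Proof of Theorem C

Call a closed class $\mathcal X$ **coherent** if any distinct $U,W\in\mathcal X_\kappa$ satisfy $U\in\mathcal X^W$ or $W\in\mathcal X^U$. For coherent $\mathcal X$, the conclusions of Theorem A imply LM. We give a second forcing with these conclusions, and then show that after a preparation it preserves the large cardinals.

### 8.1. A forcing for coherent classes

Let $\mathcal X$ be coherent. Now let $\mathbb A_\kappa$ consist of pairs $(s,u)$, where $s$ is a guess sequence of length less than $\kappa^+$ and $u\in[\mathcal X_\kappa]^{\le\kappa}$. Put $(s',u')\le(s,u)$ if $s'\supseteq s$, $u'\supseteq u$, and no new guess in $s'$ is correct for a member of $u$.

This poset is ${\le}\kappa$-directed closed. Conditions with the same $s$ are compatible, so it is $\kappa^{++}$-c.c. The generic is determined by its guess sequence $s_\kappa$. It consists of the $(s,u)$ such that $s\subseteq s_\kappa$ and no later guess is correct for a member of $u$. By density, a normal measure $U\in V$ on $\kappa$ belongs to $\mathcal X$ iff $S_U$ is bounded in $\kappa^+$.

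Let $\mathcal F_\eta$ consist of:

- the sets $Y_\xi$, for $\xi<\kappa^+$;
- the sets $\kappa\setminus B_\xi$, for $\eta\le\xi<\kappa^+$;
- the diagonal unions of $\{B_\zeta:\xi\le\zeta<\eta\}$, for $\xi<\eta$.

Let $j$ be a lift, and let $U$ be derived from $j\restriction V$. By (5.1),
$$j\text{ passes test }\eta\iff s^j=s_\kappa\text{ and }\eta=\sup\{\xi+1:\xi\in S_U\}.\tag{8.1}$$
This gives (U).

For (E), let $U\in\mathcal X_\kappa$, and put $\pi(s,u)=(s,u\cap\mathcal X^U)\in\mathbb A^U$. This map preserves order. Fix $(s,u)$ and a dense $D\subseteq\mathbb A^U$ in $M_U[G_\kappa]$. In that model, for each $x\in\Sigma$, append to $\pi(s,u)$ a blank whose domain contains $x$, and extend to $(s_x,u_x)\in D$.

By coherence, each $W\in u\setminus\mathcal X^U$ satisfies $U=W$ or $U\lhd W$. So Lemma 5.2 gives $x$ such that no new guess of $s_x$ is correct for any such $W$. Then $(s_x,u_x\cup u)\le(s,u)$, and its image under $\pi$ lies in $D$.

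Hence $\pi''A_\kappa$ generates a generic filter with sequence $s_\kappa$. Its lift passes a test by (8.1). So Proposition 4.4 applies to this iteration.

### 8.2. Lifting large embeddings

Let $\lambda>\kappa^{++}$ be regular. A **$\lambda$-embedding** is an ultrapower map $j:V\to M$, with critical point $\kappa$, by a normal fine measure on $[\lambda]^{\le\kappa^{++}}$. We have $M^\lambda\subseteq M$, and GCH gives $|j(\lambda^+)|=\lambda^+$.

In our extensions, any definable lift of $j$ to the whole extension is again a $\lambda$-embedding, since its target is generated by its range and $j''\lambda$. We also use two standard facts [Cu]. First, forcing of size at most $\lambda$ in $M$ preserves the closure of $M$ under $\lambda$-sequences. Second, over a model with this closure, one can construct a generic below any condition of a ${\le}\lambda$-closed poset that has at most $\lambda^+$ dense sets in that model.

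Consider an iteration as in Section 2 and a $\lambda$-embedding $j$. Suppose there is no inaccessible above $\theta$, and that one of the following holds.

**(S)** $\theta=\kappa$, $\lambda<j(\kappa)$, and $j(\mathbb P_\kappa)\restriction(\kappa+1)=\mathbb P_{\kappa+1}$.

**(H)** $\theta=j(\kappa)$, $\lambda=\theta^{++}$, and $j(\mathbb P_{\kappa+1})=\mathbb P_{\theta+1}$.

**Lemma 8.1.** Let $G_{\kappa+1}=G_\kappa*H_\kappa$ be generic. Assume:

$(\dagger)$ For every lift $j:V[G_\kappa]\to M[G']$ with $G_{\kappa+1}\subseteq G'$, the set $j''H_\kappa$ has a lower bound in $j(\mathbb Q_\kappa)$.

Then $G_{\kappa+1}$ extends to a generic $G_{\theta+1}$ such that $j$ extends to a $\lambda$-embedding of $V[G_{\theta+1}]$ with $G_{\theta+1}\subseteq j(G_{\kappa+1})$.

In $(\dagger)$ we always have $j\restriction\mathbb Q_\kappa\in M[G']$, since $M$ contains the restriction of $j$ to the relevant names.

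*Proof.* Let $p\in\mathbb P_\kappa$, and take a club $C$ disjoint from its domain. For each inaccessible $\delta\in\operatorname{dom}p$, extend $p(\delta)$ so that $\ell(p(\delta))\ge(\sup(C\cap\delta))^+$. After this change, $j(p)^{>\kappa}$ is $\kappa^+$-long. Thus such $p$ are dense. Since $|\mathbb P_\kappa|\le\kappa^+$, Lemma 2.1 in $M[G_{\kappa+1}]$ gives a lower bound $m$ for $\{j(p)^{>\kappa}:p\in G_\kappa\}$.

In case (S), $M$ has no inaccessible in $(\kappa,\lambda]$. So the tail of $j(\mathbb P_\kappa)$ has a dense ${\le}\lambda$-closed subset. Construct a generic for it below $m$ in $V[G_{\kappa+1}]$, and lift $j$ to $V[G_\kappa]$. The conditions of $j(\mathbb Q_\kappa)$ with $\ell\ge\lambda$ are also dense and ${\le}\lambda$-closed. Construct a generic below the bound given by $(\dagger)$, and lift again.

In case (H), force with the rest of $\mathbb P_\theta$ below $m$, and lift $j$ to $V[G_\kappa]$. Then force with $\mathbb Q_\theta$ below the bound given by $(\dagger)$. This gives $j:V[G_{\kappa+1}]\to M[G_{\theta+1}]$.

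Let $\mathbb R$ be the set of $\kappa^{++}$-long tails in $\mathbb P_{\theta+1}/G_{\kappa+1}$. It has size at most $\lambda$. Since $j(\kappa^{++})=\lambda$, Lemma 2.1 shows that $j(\mathbb R)$ is ${\le}\lambda$-directed closed. The pointwise image of the $\mathbb R$-generic belongs to $M[G_{\theta+1}]$, so it has a lower bound. Construct a generic below that bound in $V[G_{\theta+1}]$, and lift once more.

In each construction the number of dense sets is at most $|j(\lambda^+)|=\lambda^+$. ∎

### 8.3. The preparation

For Theorem C(1), start with GCH and a supercompact $\kappa$, which is possible by [Me]. Put $\theta=\kappa$. There is only a set of normal measures on $\kappa$. So a single one, $U$, is derived from $\lambda$-supercompactness ultrapowers for arbitrarily large regular $\lambda>\kappa^{++}$. Call these the *chosen embeddings*.

For Theorem C(2), let $i$ witness that $\kappa$ is 2-huge. Put $\theta=i(\kappa)$ and $\lambda=\theta^{++}$. The measure derived from $i$ using $i''\lambda$ gives a $\lambda$-embedding $j$ with $j(\kappa)=\theta$. This is the only chosen embedding, and $U$ is its derived normal measure.

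In both cases, cut off the universe at the first inaccessible above $\theta$, if there is one.

We first force a coherent class that contains the normal measure derived from the lifted chosen embeddings. At stage $\delta\in I$, suppose sequences $y_\epsilon$ have been added for $\epsilon\in I\cap\delta$. Let $\mathbb C_\delta$ consist of the sequences $y$ of normal measures on $\delta$ in $V[G_\delta]$, of length less than $\delta^{++}$, such that
$$[\epsilon\mapsto y_\epsilon]_{y(\beta)}=y\restriction\beta\qquad(\beta\in\operatorname{dom}y).$$
Order them by end-extension. This poset is ${\le}\delta^+$-directed closed and has size at most $\delta^{++}$. So it is a $\delta$-iterand with $\ell$ constantly $\delta$, and $(\dagger)$ holds for this iteration.

Let $y_\delta$ be the union of the generic at stage $\delta$, and put $\mathcal X_\delta=\operatorname{ran}y_\delta$. No subsets of $\delta$ are added from stage $\delta$ onward. So $\mathcal X$ is a coherent class of normal measures in $V[G_{\theta+1}]$.

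We choose $H_\kappa$ as follows. Let $\mathbb C^U$ be stage $\kappa$ of $j_U(\mathbb P_\kappa)$. In $V[G_\kappa]$ it is ${\le}\kappa$-closed by Lemma 2.3(c), and $M_U[G_\kappa]$ has at most $|j_U(\kappa)|=\kappa^+$ dense subsets of it. So there is an $M_U[G_\kappa]$-generic $H^0\subseteq\mathbb C^U$ in $V[G_\kappa]$. Its union $y^0$ belongs to $\mathbb C_\kappa$.

By Lemma 2.4, $H^0$ gives a lift $j_0:V[G_\kappa]\to M_U[G^0]$, definable in $V[G_\kappa]$. It is the ultrapower by a normal measure $W_0$, and $[\epsilon\mapsto y_\epsilon]_{W_0}=y^0$. Hence $y^0{}^\frown W_0\in\mathbb C_\kappa$. Choose $H_\kappa$ to contain this condition. Then $H^0\subseteq H_\kappa$ and $W_0\in\mathcal X_\kappa$.

**Lemma 8.2.** If $j:V[G_\kappa]\to M[G']$ lifts a chosen embedding and $G_{\kappa+1}\subseteq G'$, then its derived normal measure is $W_0$.

*Proof.* Let $k:M_U\to M$ be the factor map. It fixes every ordinal $\le\kappa^+$, so it fixes $\mathbb P_\kappa$ and each of its conditions. Thus it extends to $k:M_U[G_\kappa]\to M[G_\kappa]$. This map fixes all subsets of $\kappa^+$ in its domain, and therefore all conditions of $\mathbb C^U$. Hence $k''(G_\kappa*H^0)\subseteq G_{\kappa+1}$.

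Also $k(j_U(p))=j(p)\in G'$ for $p\in G_\kappa$. The description of $G^0$ in Lemma 2.4 now gives $k''G^0\subseteq G'$. So $k$ extends to $M_U[G^0]$, with $k\circ j_0=j$ and $k(\kappa)=\kappa$. Thus $j$ and $j_0$ have the same derived normal measure. ∎

Apply Lemma 8.1, and let $V_1=V[G_{\theta+1}]$. In case (S), this one extension works for all the chosen embeddings. In $V_1$, GCH holds and $\mathcal X$ is coherent. Each chosen embedding has become a $\lambda$-embedding $j$ whose derived normal measure is $W_0\in\mathcal X_\kappa$, and
$$j(\mathcal X)_\delta=\mathcal X_\delta\qquad\text{for all }\delta\le\theta.$$

### 8.4. The final model

Over $V_1$, force with the iteration of Section 8.1 for $\mathcal X$. The extension satisfies LM. The agreement between $j(\mathcal X)$ and $\mathcal X$, together with the closure of the target model, gives (S) or (H) for this iteration. It remains to check $(\dagger)$.

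Let $j:V_1[G_\kappa]\to M[G']$ be a lift with $G_{\kappa+1}\subseteq G'$. Then $s^j=s_\kappa$ and $g^j=g_\kappa$. Since $W_0\in\mathcal X$, the set $S_{W_0}$ is bounded. So $j$ passes some test $\eta$ by (8.1). Put $t=g_\kappa{}^\frown\eta$. By Lemma 4.1,
$$D=\{(j(a),j(T)_t):(a,T)\in H_\kappa\}$$
is a directed subset of $j(\mathbb Q_\kappa)$. It belongs to $M[G']$ and has size at most $\kappa^{++}$ there.

By Lemma 3.1(b), some $T$ in the generic satisfies $\ell(T_r)\ge\delta^{++}$ for all $\delta<\kappa$ and all $r\in T$ of length $\delta+1$. For this $T$ we have $\ell(j(T)_t)\ge\kappa^{++}$. Since $j(\mathbb Q_\kappa)$ is a $j(\kappa)$-iterand, $D$ has a lower bound. This proves $(\dagger)$.

By Lemma 8.1, $\kappa$ remains supercompact in case (S). In case (H) it remains huge, for a suitable generic. Finally, if $\kappa$ is huge, then $V_\kappa$ satisfies Vopěnka's principle and has a proper class of extendible cardinals [Kan2, §24]. It also inherits LM. This proves Theorem C. ∎
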